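\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\calC}{\mathcal C}
\newcommand{\calG}{\mathcal G}
\newcommand{\calH}{\mathcal H}
\newcommand{\calK}{\mathcal K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\be}{\mathbf e}
\newcommand{\bh}{\mathbf h}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\wcol}{wcol}

\title{\vspace{-0.7cm}Almost linear Ramsey universal graphs\\ for bounded-degree planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for all constants $t$ and $\Delta$ there is a graph with $n^{1+o(1)}$ vertices and edges such that, in every $t$-colouring of its edges, one colour contains an induced copy of every $n$-vertex planar graph of maximum degree at most $\Delta$. Hence the size-Ramsey, induced Ramsey and induced size-Ramsey numbers of these graphs are all $n^{1+o(1)}$. The earlier bounds on the size-Ramsey number were $n^{3/2+o(1)}$ for bounded-degree planar graphs and $O(n^{5/4})$ for the square grid. The result extends to every class with strongly sublinear separators, and to maximum degree $n^{o(1)}$.

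The host graph is explicit and is built from a product of de Bruijn graphs. The proof combines Gallai's theorem, dependent random choice, and a decomposition modelled on asymptotic dimension.
\end{abstract}

\section{Introduction}

A graph $\Gamma$ is \emph{universal} for a family $\calH$ if every member of $\calH$ is isomorphic to a subgraph of $\Gamma$, and \emph{induced universal} if these subgraphs can be taken to be induced. For the $n$-vertex graphs of maximum degree $\Delta$, the optimal sizes are known. Universal graphs need $\Theta(n^{2-2/\Delta})$ edges, by Alon and Capalbo \cite{AC}, and induced universal graphs need $\Theta(n^{\Delta/2})$ vertices, by Alon and Nenadov \cite{AN}. For planar graphs of bounded degree both quantities are linear \cite{Cap,Chung}.

We study universality that survives a partition of the edges. Call $\Gamma$ \emph{$t$-partition induced universal} for $\calH$ if every $t$-colouring of $E(\Gamma)$ has a colour $c$ with the following property: each $H\in\calH$ is isomorphic to an induced subgraph of $\Gamma$ all of whose edges have colour $c$. Such a graph bounds three classical parameters of each $H\in\calH$. The \emph{size-Ramsey number} of $H$, introduced by Erd\H{o}s, Faudree, Rousseau and Schelp \cite{EFRS}, is the least number of edges in a graph whose every $t$-colouring contains a monochromatic copy of $H$. If the copy has to be induced, the least numbers of vertices and of edges are the \emph{induced Ramsey number} and the \emph{induced size-Ramsey number}.

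These parameters have been studied extensively for $n$-vertex graphs of bounded degree. The size-Ramsey number is linear for paths \cite{Beck1}, for trees \cite{FP} and for graphs of bounded treewidth \cite{BKMMMMP,KLWY}. The last two results also hold for induced copies \cite{GH,HS}. R\"odl and Szemer\'edi \cite{RS} showed that the size-Ramsey number is not always linear, and Tikhomirov \cite{Tik} raised their lower bound to $n\exp(\Omega(\sqrt{\log n}))$. In the other direction, the bound $n^{2-1/\Delta+o(1)}$ of Kohayakawa, R\"odl, Schacht and Szemer\'edi \cite{KRSS} was recently improved to $n^{2-2/\Delta+O(\Delta^{-2})}$ by Campos, Dahia, Marciano and Mota \cite{CDMM}. For the induced Ramsey number, Conlon, Fox and Zhao \cite{CFZ} proved the bound $O(n^{2\Delta+8})$.

The first natural examples of large treewidth are grids and planar graphs, and for these a polynomial gap has remained. Clemens, Miralaei, Reding, Schacht and Taraz \cite{CMRST} bounded the size-Ramsey number of the $\sqrt n\times\sqrt n$ grid by $n^{3/2+o(1)}$, and Conlon, Nenadov and Truji\'c \cite{CNT} improved this to $O(n^{5/4})$. For planar and minor-free graphs of bounded degree, Dragani\'c, Kaufmann, Munh\'a Correia, Petrova and Steiner \cite{DKMPS} obtained $n^{3/2}$ up to logarithmic factors. As far as we know, these are the best earlier bounds. We show that the correct exponent is $1$ in all these cases, even for induced copies and with one host graph for the whole family.

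A class $\calC$ has \emph{strongly sublinear separators} if it is closed under taking subgraphs and there are $C,\beta>0$ such that every $m$-vertex graph in $\calC$ has a set of at most $Cm^{1-\beta}$ vertices whose removal leaves components with at most $2m/3$ vertices. Examples are planar graphs \cite{LT}, all proper minor-closed classes \cite{AST}, and the subgraphs of grids of any fixed dimension.

\begin{theorem}\label{thm:main}
Let $\calC$ be a class with strongly sublinear separators. For every integer $t\ge 2$ and every $\eps>0$ there is $\gamma>0$ such that the following holds for all large $n$. There is a graph with at most $n^{1+\eps}$ vertices and at most $n^{1+\eps}$ edges which is $t$-partition induced universal for the family of all $H\in\calC$ with at most $n$ vertices and maximum degree at most $n^\gamma$.
\end{theorem}

In particular, all three Ramsey parameters of an $n$-vertex planar graph of maximum degree $n^{o(1)}$ are at most $n^{1+o(1)}$. The condition on the degree is necessary, since some $n$-vertex trees of maximum degree $\Delta$ have size-Ramsey number $\Omega(n\Delta)$ \cite{Beck2}. Our $o(1)$ term tends to zero very slowly, and we do not decide whether the size-Ramsey number of the grid is linear.

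Theorem \ref{thm:main} follows from a more general statement, which needs two definitions. We say that $H$ is \emph{$(k,r,s)$-separable} if there is a partition $V(H)=V_1\cup\dots\cup V_k$, with empty parts allowed, such that for every component $Z$ of every graph $H^r[V_a]$ at most $s$ vertices of $H$ lie within distance $r$ of $Z$. Here $H^r$ joins the vertices at distance at most $r$ in $H$.

Next, given a linear order on $V(H)$, let $W(v)$ be the set of all $x$ for which some path of length at most $3$ from $v$ to $x$ has $x$ as its smallest vertex. Note that $v\in W(v)$. The \emph{weak colouring number} $\wcol_3(H)$ is the minimum of $\max_v|W(v)|$ over all orders. It is at most $(\Delta+1)^3$ if $H$ has maximum degree $\Delta$.

\begin{theorem}\label{thm:general}
For all integers $d,t\ge2$ and every $\eps>0$ there is $\delta>0$ such that for every $k$ there is $r$ for which the following holds for all large $n$. There is a graph $\Gamma$ with at most $n^{1+\eps}$ vertices and at most $n^{1+\eps}$ edges which is $t$-partition induced universal for the family of all $(k,r,n^\delta)$-separable graphs $H$ with at most $n$ vertices and $\wcol_3(H)\le d$.
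\end{theorem}

Theorem \ref{thm:general} also covers the finite subgraphs of any fixed bounded-degree graph of finite asymptotic dimension. Indeed, by the definition of that notion there is one $k$ such that, for each $r$, all these subgraphs are $(k,r,s)$-separable with $s$ independent of $n$. An example is the product of two infinite binary trees, whose subgraphs do not have strongly sublinear separators \cite{BST}.

Section \ref{sec:overview} explains the ideas of the proof. Section \ref{sec:prelim} collects the tools and deduces Theorem \ref{thm:main} from Theorem \ref{thm:general}. We define $\Gamma$ in Section \ref{sec:construction} and prove Theorem \ref{thm:general} in Section \ref{sec:proof}, which ends with a remark on algorithms. The constants are not optimised.

\medskip
\noindent\textbf{Notation.} We write $[m]=\{1,\dots,m\}$. For $U\subseteq V(H)$, the set of vertices within distance $r$ of $U$ is $N_r(U)$. The distance from a vertex to a set that it cannot reach is infinite. For $\bz\in\Z^D$ we put $\|\bz\|=\max_i|z_i|$. Elements of $[q]$ are called \emph{symbols}, and a \emph{word} is a sequence of symbols. Asymptotic notation refers to $n\to\infty$, and a \emph{constant} is a quantity independent of $n$, of $H$ and of the colouring.

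\section{Overview of the proof}\label{sec:overview}

The linear universal graphs for bounded-degree planar graphs follow a hierarchy of separators, and each of their edges serves one level of the hierarchy. A colouring that distinguishes the levels destroys them. We need a sparse host whose edges can serve in many different places of $H$. As in \cite{AC,AN}, our host is a product, and each factor receives a simple image of $H$.

Each factor is a power of a de Bruijn graph. Its vertices are the words of length $L$ over $[q]$, and two words are adjacent if they agree after a shift by at most $S$ places. If $L$ is much larger than $S$, the degree is a tiny power of the number of vertices. A subdivided star maps naturally into this graph: write a variable at each of its vertices, slide a window of length $L$ along the legs, and then substitute symbols for the variables.

We use $D$ factors. In each of them, a separator of $H$ is sent to the centre of a subdivided star, and each remaining piece is sent down its own leg. Many vertices share the variables near the centre, so those variables do not help to tell vertices apart. However, we can arrange that each vertex reaches the far end of a leg in all but $k$ of the factors. For $D$ much larger than $k$ the loss is negligible. It is essential that $D$ does not depend on $L$.

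Now let the edges be coloured. By Ramsey's theorem, a positive proportion of all constant-size sets of symbols are such that the colour of an edge written with these symbols depends only on its vector of shifts. We cannot remove this last dependence. Instead, we use Gallai's theorem to add offsets to the windows and to rescale their steps, so that all the shift vectors we need have the same colour. The shifts this requires are bounded in terms of $D$, but independently of $L$. We can therefore choose $L$ afterwards and keep the degree small.

It remains to substitute symbols for the variables so that each edge of $H$ is written with a good set of symbols. Dependent random choice lets us do this greedily, with $q^{1-\delta}$ options at each step, provided that each variable interacts with only boundedly many earlier ones. The freedom of choice spreads $H$ almost evenly over the product. The few remaining collisions and unwanted edges are removed by short additional words, called keys. These play the role of the names in the labelling scheme of Kannan, Naor and Rudich \cite{KNR}.

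\section{Preliminaries}\label{sec:prelim}

\subsection{Monochromatic cubes around differences}

We use Ramsey's theorem for uniform hypergraphs, and the following finite form of Gallai's theorem (see \cite{GRS} for both).

\begin{theorem}[Gallai]\label{thm:gallai}
For all $D,M,m\ge1$ there is $N$ such that every $m$-colouring of $\Z^D$ has a monochromatic set of the form $\bb+\mu\{-M,\dots,M\}^D$, with $\bb\in\Z^D$, $\|\bb\|\le N$ and $\mu\in[N]$.
\end{theorem}

The next lemma is a simple instance of Deuber's iteration \cite{Deu}. Much more general results in several dimensions appear in \cite{BJM}.

\begin{lemma}\label{lem:offsets}
For all $D,R,m\ge1$ there is an integer $A$ with the following property. For every $m$-colouring of $\Z^D$ there are $\lambda\in[A]$ and $\ba_1,\dots,\ba_R\in\Z^D$ with $\|\ba_j\|\le A$ such that, for all $j<j'$, the set
\[
\ba_{j'}-\ba_j+\lambda\{-1,0,1\}^D
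\]
is monochromatic. Its colour may depend on $j$ and $j'$.
\end{lemma}

\begin{proof}
We use induction on $R$, the case $R=1$ being trivial. Let $A'$ work for $R-1$, let $N$ be given by Theorem \ref{thm:gallai} for $M=2A'$, and put $A=NA'$. Given a colouring $\Psi$, take a monochromatic set $\bb+\mu\{-M,\dots,M\}^D$. The induction hypothesis for the colouring $\bz\mapsto\Psi(\mu\bz)$ gives $\lambda'$ and $\ba_1',\dots,\ba'_{R-1}$. Put $\lambda=\mu\lambda'$, $\ba_j=\mu\ba'_j$ for $j<R$, and $\ba_R=\bb$. The sets with $j'<R$ are monochromatic by induction. Those with $j'=R$ are contained in $\bb+\mu\{-M,\dots,M\}^D$.
\end{proof}

\subsection{Dependent random choice}

Let $\calK$ be a finite set of \emph{coordinates}. For $g\in[q]^\calK$, $\nu\in\calK$ and $\omega\in[q]$, let $g[\nu\to\omega]$ be obtained from $g$ by writing $\omega$ in coordinate $\nu$. The following lemma is a hypergraph version of the two-sided dependent random choice of Kostochka and Sudakov \cite{KS}. Fox, Sankar, Simkin, Zhou and Zhou \cite{FSSZZ} use statements of this kind to embed hypergraphs of bounded skeletal degeneracy. We include a proof.

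\begin{lemma}\label{lem:drc}
Let $K=|\calK|$, $B\ge1$ and $\alpha,\delta>0$ be fixed, and let $q$ be large. Every $\calG\subseteq[q]^\calK$ with $|\calG|\ge\alpha q^K$ has a non-empty subset $\calG'$ with the following property. For every $\nu\in\calK$ and all $g_1,\dots,g_B\in\calG'$, not necessarily distinct, there are at least $q^{1-\delta}$ symbols $\omega$ such that $g_l[\nu\to\omega]\in\calG'$ for all $l\in[B]$.
\end{lemma}

\begin{proof}
Put $T=\lceil(KB+1)/\delta\rceil$. For each $\nu\in\calK$ sample $T$ symbols, all uniformly and independently, and let $Y_\nu$ be the set of symbols obtained. Define
\[
\calG'=\Big\{g\in[q]^\calK \;:\; \prod_{\nu\in\calK}\big(Y_\nu\cup\{g(\nu)\}\big)\subseteq\calG\Big\}.
\]
Then $\calG'\subseteq\calG$, and $\calG'$ is non-empty whenever $\prod_\nu Y_\nu\subseteq\calG$. Applying Jensen's inequality once in each coordinate shows that the last event has probability at least $\alpha^{T^K}$.

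Fix $\nu$ and arbitrary $g_1,\dots,g_B\in[q]^\calK$. Let $\Omega$ be the set of symbols $\omega$ such that
\[
\{\omega\}\times\prod_{\nu'\ne\nu}\big(Y_{\nu'}\cup\{g_l(\nu')\}\big)\subseteq\calG\qquad\text{for all }l\in[B],
\]
where $\omega$ stands in coordinate $\nu$. The set $\Omega$ is independent of $Y_\nu$. Hence the event that $|\Omega|<q^{1-\delta}$ and $Y_\nu\subseteq\Omega$ has probability at most $q^{-\delta T}\le q^{-KB-1}$. There are $Kq^{KB}$ such events, and $K/q<\alpha^{T^K}$ for large $q$. So for some outcome $\calG'$ is non-empty and none of these events occurs.

Take such an outcome and suppose that $g_1,\dots,g_B\in\calG'$. Then $Y_\nu\subseteq\Omega$, and therefore $|\Omega|\ge q^{1-\delta}$. For every $\omega\in\Omega$ we have $Y_\nu\cup\{\omega\}\subseteq\Omega$, which says precisely that $g_l[\nu\to\omega]\in\calG'$ for all $l$.
\end{proof}

\subsection{Graph-decomposition results}

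We first show that small separators imply separability, with a number of parts that does not depend on the radius.

\begin{lemma}\label{lem:sep}
Let $\calC$ have strongly sublinear separators. For every $\delta>0$ there is $k$ such that for every $r\ge1$ there is $\gamma>0$ for which the following holds for all large $n$. Every $H\in\calC$ with at most $n$ vertices and maximum degree at most $n^\gamma$ is $(k,r,n^\delta)$-separable.
\end{lemma}

\begin{proof}
Let $C,\beta$ be the constants of $\calC$, and put $s=n^\delta$. We recall that every $m$-vertex graph in $\calC$ has a set of at most $C'ms^{-\beta}$ vertices whose removal leaves components of size at most $s$, where $C'=C/(1-(2/3)^\beta)$. To see this, repeatedly remove a separator from any component of size $m'>s$, and charge $C(m')^{-\beta}$ to each vertex of that component. The components in which a given vertex is charged shrink by a factor of at least $3/2$ each time, so its total charge is at most $C's^{-\beta}$.

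Put $k=\lfloor2/(\beta\delta)\rfloor+1$ and $\gamma=\beta\delta/(5r)$. A ball of radius $r$ in $H$ has at most $b=2^rn^{\beta\delta/5}$ vertices. Let $U_0=V(H)$. Given $U_{a-1}$, put $F=H[N_r(U_{a-1})]$, and choose a set $X$ of at most $C'b|U_{a-1}|s^{-\beta}$ vertices such that all components of $F-X$ have size at most $s$. Define
\[
U_a=U_{a-1}\cap N_r(X)\qquad\text{and}\qquad V_a=U_{a-1}\setminus U_a .
\]
For large $n$ we have $|U_a|\le C'b^2s^{-\beta}|U_{a-1}|\le n^{-\beta\delta/2}|U_{a-1}|$. Thus $U_k=\emptyset$, and $V_1,\dots,V_k$ partition $V(H)$.

The ball of radius $r$ around a vertex of $V_a$ is connected, lies in $F$ and avoids $X$. So it lies in one component of $F-X$. Consequently, for each component $Z$ of $H^r[V_a]$, the whole of $N_r(Z)$ lies in one component of $F-X$, and $|N_r(Z)|\le s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:general}]
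A class with strongly sublinear separators has bounded expansion, by Dvo\v{r}\'ak and Norin \cite{DN}, and $\wcol_3$ is bounded on every class of bounded expansion, by Zhu \cite{Zhu}. So there is $d\ge2$ with $\wcol_3(H)\le d$ for all $H\in\calC$. (For graphs of bounded degree these two results are not needed.) Take $\delta$ from Theorem \ref{thm:general}, then $k$ from Lemma \ref{lem:sep}, then $r$ from Theorem \ref{thm:general}, and finally $\gamma$ from Lemma \ref{lem:sep}.
\end{proof}

The next lemma provides the maps into subdivided stars. In the $i$-th star, $\sigma_i(v)$ names the leg of $v$, and $h_i(v)$ measures how far along this leg $v$ lies. The argument is modelled on the use of nerves of covers in dimension theory. Compare Dranishnikov's embedding of spaces of finite asymptotic dimension into products of trees \cite{Dra}.

\begin{lemma}\label{lem:stars}
Let $D,w\ge1$ be integers, let $r=(4D+2)w$, and let $H$ be $(k,r,s)$-separable. Then to each vertex $v$ one can assign numbers $h_1(v),\dots,h_D(v)\in\{0,\dots,w\}$ and sets $\sigma_1(v),\dots,\sigma_{D+1}(v)$ of size at most $k$ such that the following hold.
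\begin{enumerate}[(S1)]
\item If $uv\in E(H)$ and $i\in[D]$, then $|h_i(u)-h_i(v)|\le1$. If moreover $h_i(u),h_i(v)>0$, then $\sigma_i(u)=\sigma_i(v)$.
\item For each $v$ there are at least $D-k$ indices $i$ with $h_i(v)=w$.
\item For each $v$ and $i$, at most $s$ vertices $u$ satisfy $\sigma_i(u)=\sigma_i(v)$.
\item If $\dist(u,v)\le2$ and $i<i'\le D+1$, then $\sigma_i(u)\subseteq\sigma_{i'}(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V_1,\dots,V_k$ witness separability, and call the components of the graphs $H^r[V_a]$ \emph{clusters}. Two clusters in the same $V_a$ are at distance more than $r$. So each $V_a$ has at most one cluster within distance $r/2$ of a given vertex. Put $\theta_i=(2i-1)w$, and note that $\theta_{D+1}=r/2$. Let $\sigma_i(v)$ be the set of clusters at distance less than $\theta_i$ from $v$, and let
\[
h_i(v)=\min\Big\{w,\ \min_{a\in[k]}\big|\dist(v,V_a)-\theta_i\big|\Big\}.
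\]
Then $|\sigma_i(v)|\le k$.

The first part of (S1) holds since distances to a set change by at most one along an edge. For the second part, let $Z\subseteq V_a$ belong to $\sigma_i(u)$. Then $\dist(v,Z)\le\theta_i\le r/2$, and so $\dist(v,Z)=\dist(v,V_a)$. This number differs from $\theta_i$ because $h_i(v)>0$. Hence $Z\in\sigma_i(v)$, and the reverse inclusion is symmetric.

If $h_i(v)<w$, then $(2i-2)w<\dist(v,V_a)<2iw$ for some $a$. Each $a$ accounts for at most one $i$, which gives (S2). If $Z$ is the cluster containing $v$, then $Z\in\sigma_i(v)$, and so every $u$ with $\sigma_i(u)=\sigma_i(v)$ lies in $N_r(Z)$. This gives (S3). Finally, (S4) holds because $\theta_{i'}\ge\theta_i+2$.
\end{proof}

\section{The construction}\label{sec:construction}

Let $d,t$ and $\eps$ be given, where we may assume that $\eps\le1$. Choose $R\ge2$ such that every $t$-colouring of the edges of $K_R$ contains a monochromatic $K_d$, and put
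\[
\delta=\frac{\eps}{20R}\le\frac1{40}.
\]
Given $k$, let $D=\lceil k/\delta\rceil$, and let $A$ be given by Lemma \ref{lem:offsets} for $D$, $R$ and $m=t^{\binom R2}$. Define further constants by
\[
S=3A,\qquad L=\lceil2S/\delta\rceil,\qquad w=L+2A,\qquad r=(4D+2)w,\qquad \kappa=\lceil5\delta DL\rceil .
\]
The size of the alphabet is
\[
q=\big\lceil n^{(1+5\delta)/(DL)}\big\rceil .
\]
We have $D-k\ge(1-\delta)D$, $(1-\delta)^2(1+5\delta)\ge1+\delta$ and $5\delta DL\le\kappa\le6\delta DL$. Therefore, for large $n$,
\begin{align}
q^{DL}&\le2n^{1+5\delta}, & q^{(1-\delta)(D-k)L}&\ge n^{1+\delta},\label{eq:words}\\
q^{\kappa}&\le n^{7\delta}, & q^{(1-\delta)\kappa}&\ge n^{5\delta}.\label{eq:keys}
\end{align}

Two words $x,x'\in[q]^L$ are \emph{close} if there is an integer $z$ with $|z|\le S$ such that $x'(p)=x(p+z)$ whenever $p,p+z\in[L]$. A \emph{position} is a tuple $\bx=(x_1,\dots,x_D)$ of words in $[q]^L$. Positions $\bx$ and $\bx'$ are \emph{close} if $x_i$ and $x_i'$ are close for every $i$. This relation is reflexive and symmetric. As $S/L\le\delta/2$, the number of positions close to a given one is at most
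\begin{equation}\label{eq:close}
\big((2S+1)q^S\big)^D\le n^\delta .
\end{equation}

The vertices of $\Gamma$ are the triples $(j,\bx,\by)$, where $j\in[R]$, $\bx$ is a position, and $\by=(y_1,\dots,y_R)$ is a tuple of words in $[q]^\kappa$. Vertices $(j,\bx,\by)$ and $(j',\bx',\by')$ are adjacent if and only if
\begin{enumerate}[(E1)]
\item $j\ne j'$,
\item $\bx$ and $\bx'$ are close, and
\item $y_{j'}=y'_j$.
\end{enumerate}
By \eqref{eq:words}--\eqref{eq:close}, the graph $\Gamma$ has at most $2Rn^{1+5\delta+7R\delta}\le n^{1+\eps/2}$ vertices, and its maximum degree is at most $Rn^{\delta+7(R-1)\delta}\le n^{\eps/2}$. So it has the size claimed in Theorem \ref{thm:general}.

\section{Proof of Theorem \ref{thm:general}}\label{sec:proof}

Let $n$ be large, and fix a $t$-colouring of $E(\Gamma)$. We first choose the colour, without reference to $H$.

Let $\calK$ consist of the following coordinates:
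\begin{itemize}
\item the pairs $(i,p)$, where $i\in[D]$ and $p$ is an integer with $-A-L<p\le A(w+1)$;
\item the pairs $(\{j,j'\},l)$, where $j,j'\in[R]$ may be equal and $l\in[\kappa]$.
\end{itemize}
The number $K=|\calK|$ is a constant. We order $\calK$ by listing the coordinates of the first kind lexicographically, followed by the others in any fixed order.

For $g\in[q]^\calK$, $j\in[R]$ and $\be\in\{-A,\dots,A(w+1)\}^D$, let $g\langle j,\be\rangle$ be the vertex $(j,\bx,\by)$ of $\Gamma$ with
\[
x_i=\big(g(i,e_i-L+1),\dots,g(i,e_i)\big),\qquad
y_{j'}=\big(g(\{j,j'\},1),\dots,g(\{j,j'\},\kappa)\big).
\]
A \emph{type} is a triple $(j,j',\bz)$ with $1\le j<j'\le R$, $\bz\in\Z^D$ and $\|\bz\|\le S$. If $(j,j',\be'-\be)$ is a type, then $g\langle j,\be\rangle$ and $g\langle j',\be'\rangle$ satisfy (E1)--(E3), and so they are adjacent.

\begin{claim}\label{cl:homog}
There is a constant $\alpha>0$, a map $\psi$ from types to colours, and a set $\calG\subseteq[q]^\calK$ with $|\calG|\ge\alpha q^K$ such that the following holds. Whenever $g\in\calG$ and $(j,j',\be'-\be)$ is a type, the edge between $g\langle j,\be\rangle$ and $g\langle j',\be'\rangle$ has colour $\psi(j,j',\be'-\be)$.
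\end{claim}

\begin{proof}
Consider a type $\tau=(j,j',\bz)$, and $\be,\be'$ with $\be'-\be=\bz$. For each $i$, the two vertices $g\langle j,\be\rangle$ and $g\langle j',\be'\rangle$ together read an interval of $L+|z_i|$ coordinates $(i,p)$. One of them reads the first $L$ and the other the last $L$, according to the sign of $z_i$. The coordinates of the second kind that they read depend only on $j$ and $j'$. So the number $m_\tau$ of coordinates read depends only on $\tau$. Moreover, if the symbols in these coordinates are listed in the order of $\calK$, then the two vertices are obtained from the list by a rule that depends only on $\tau$.

Applied to the increasing list of the elements of an $m_\tau$-subset of $[q]$, this rule gives an edge of $\Gamma$. Give the subset the \emph{$\tau$-colour} equal to the colour of that edge. Call a $K$-subset of $[q]$ \emph{homogeneous} if, for every type $\tau$, all its $m_\tau$-subsets have the same $\tau$-colour. Apply Ramsey's theorem once for each of the constantly many types. This gives a constant $q_0$ such that every $q_0$-subset of $[q]$ contains a homogeneous $K$-subset. By double counting, there are at least $\binom qK/\binom{q_0}K$ homogeneous sets.

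Each homogeneous set defines a map from types to colours, and a constant proportion of them define the same map $\psi$. Let $\calG$ consist of the increasing maps $g\colon\calK\to[q]$ whose image is one of these sets.
\end{proof}

Colour each $\bz\in\Z^D$ with $\|\bz\|\le S$ by the list $(\psi(j,j',\bz))_{j<j'}$, and colour the other points arbitrarily with the same $t^{\binom R2}$ colours. Let $\lambda$ and $\ba_1,\dots,\ba_R$ be given by Lemma \ref{lem:offsets}. All points of the sets in that lemma have norm at most $3A=S$. Now colour each pair $j<j'$ in $[R]$ by $\psi(j,j',\ba_{j'}-\ba_j)$. By the choice of $R$, there are a colour $c$ and a set $J\subseteq[R]$ of size $d$ such that
\begin{equation}\label{eq:colour}
\psi\big(j,j',\ba_{j'}-\ba_j+\lambda\bz\big)=c\qquad\text{for all $j<j'$ in $J$ and all $\bz\in\{-1,0,1\}^D$.}
\end{equation}

\medskip
Let $H$ be a $(k,r,n^\delta)$-separable graph with at most $n$ vertices and $\wcol_3(H)\le d$. We shall find an induced copy of $H$ in colour $c$. Note that separability gives $\deg(v)+1\le n^\delta$ for every vertex $v$.

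Fix an order on $V(H)$ with $|W(v)|\le d$ for all $v$. Going through the vertices in this order, assign to each $v$ a \emph{part} $j(v)\in J$ that differs from the parts of all the other vertices of $W(v)$. Adjacent vertices then have different parts. So do two earlier neighbours $x<x'$ of a vertex $v$, since the path $x',v,x$ shows that $x\in W(x')$.

For $j'\in[R]$, let $o(v,j')$ be the earlier neighbour of $v$ in part $j'$ if there is one, and let $o(v,j')=v$ otherwise. We say that $v$ \emph{holds} the \emph{key}
\[
\big(o(v,j'),\{j(v),j'\}\big).
\]
The first entry of a key is its \emph{owner} and the second is its \emph{slot}. A vertex holds at most one key with a given slot. A key is held only by its owner and by neighbours of its owner, and thus by at most $n^\delta$ vertices. Since $o(v,j(v))=v$, the key $(v,\{j(v)\})$ is held by $v$ alone.

Take $h_i$ and $\sigma_i$ from Lemma \ref{lem:stars}, write $\bh(v)=(h_1(v),\dots,h_D(v))$, and put
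\[
\be(v)=\ba_{j(v)}+\lambda\bh(v)\in\{-A,\dots,A(w+1)\}^D .
\]
We now introduce formal \emph{variables}, each with a coordinate in $\calK$. The set $X(v)$ of variables of a vertex $v$ consists of the following.
\begin{itemize}
\item For $i\in[D]$ and $e_i(v)-L<p\le e_i(v)$, it contains the \emph{central variable} $(i,p)$ if $p\le A$, and the \emph{leg variable} $(i,p,\sigma_i(v))$ if $p>A$. In both cases the coordinate is $(i,p)$.
\item For each key $(x,\pi)$ held by $v$, it contains the \emph{key variables} $(x,\pi,l)$ for $l\in[\kappa]$. The coordinate of $(x,\pi,l)$ is $(\pi,l)$.
\end{itemize}
If $h_i(v)=0$, then $e_i(v)\le A$, and so the $L$ variables of $v$ with index $i$ are all central. If $h_i(v)=w$, then $e_i(v)\ge L+A$, and so they are all leg variables. We write $\nu(\xi)$ for the coordinate of a variable $\xi$, and $X(uv)=X(u)\cup X(v)$ for an edge $uv$.

\begin{claim}\label{cl:keys}
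Vertices $u,v$ in different parts $j,j'$ hold the same key with slot $\{j,j'\}$ if and only if they are adjacent. If they are adjacent, then distinct variables in $X(uv)$ have distinct coordinates.
\end{claim}

\begin{proof}
Suppose that $u<v$ are adjacent. Then $o(v,j)=u$. Every earlier neighbour of $u$ lies in $W(v)\setminus\{v\}$, and so it is not in part $j'$. Hence $o(u,j')=u$, and the two keys agree. Conversely, suppose that $o(u,j')=o(v,j)$. This vertex is in part $j$ or $j'$, say in part $j$. Then $o(u,j')=u$. So $o(v,j)=u$, and $u$ is a neighbour of $v$.

For the second statement, note that the variables of a single vertex have distinct coordinates. The only slot common to $u$ and $v$ is $\{j,j'\}$, where they hold the same key. Suppose that both have a variable with coordinate $(i,p)$. If $p\le A$, it is the same central variable. If $p>A$, then $h_i(u),h_i(v)>0$, and it is the same leg variable by (S1).
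\end{proof}

An assignment $f$ of symbols to the variables defines a map
\[
\phi(v)=\big(j(v),\bx(v),\by(v)\big)\in V(\Gamma).
\]
Here the word $x_i(v)$ lists the values of the $L$ variables of $v$ with index $i$, in increasing order of $p$. The word $y_{j'}(v)$ is the \emph{word of the key} that $v$ holds in slot $\{j(v),j'\}$, that is, the list of the values of its $\kappa$ variables. We say that $u$ and $v$ \emph{conflict} if $\bx(u)$ and $\bx(v)$ are close. We aim for the following two properties.
\begin{enumerate}[(H1)]
\item For every edge $uv$ there is $g\in\calG$ with $f(\xi)=g(\nu(\xi))$ for all $\xi\in X(uv)$.
\item If two conflicting vertices hold different keys with the same slot, then these keys have different words.
\end{enumerate}

\begin{claim}\label{cl:embed}
If $f$ satisfies (H1) and (H2), then $\phi$ is an induced embedding of $H$ into $\Gamma$, and all edges of its image have colour $c$.
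\end{claim}

\begin{proof}
Let $uv$ be an edge with $j=j(u)<j'=j(v)$, and take $g$ from (H1). Then $\phi(u)=g\langle j,\be(u)\rangle$ and $\phi(v)=g\langle j',\be(v)\rangle$. Furthermore,
\[
\be(v)-\be(u)=\ba_{j'}-\ba_j+\lambda\big(\bh(v)-\bh(u)\big),
\]
and $\bh(v)-\bh(u)\in\{-1,0,1\}^D$ by (S1). By Claim \ref{cl:homog} and \eqref{eq:colour}, the vertices $\phi(u)$ and $\phi(v)$ are joined by an edge of colour $c$.

Suppose that $\phi(u)=\phi(v)$ for some $u\ne v$. Then $u$ and $v$ conflict and lie in the same part $j$. The different keys $(u,\{j\})$ and $(v,\{j\})$ have the same word, contrary to (H2). So $\phi$ is injective.

Finally, suppose that $\phi(u)$ and $\phi(v)$ are adjacent. By (E1) and (E2), $u$ and $v$ lie in different parts $j,j'$ and conflict. By (E3), their keys with slot $\{j,j'\}$ have the same word. By (H2) they are the same key, and so $uv\in E(H)$ by Claim \ref{cl:keys}.
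\end{proof}

It remains to find $f$. We order the variables as follows. The central variables come first. They are followed by the leg variables, in increasing order of the index $i$. The key variables come last, in the order of their owners, with the $\kappa$ variables of each key consecutive. Remaining ties are broken arbitrarily. Two variables \emph{interact} if both lie in $X(uv)$ for some edge $uv$.

\begin{claim}\label{cl:degenerate}
Every variable interacts with at most $b=K(2^k+d)$ earlier variables.
\end{claim}

\begin{proof}
Fix a variable $\xi$. It suffices to show that, for each coordinate, at most $2^k+d$ earlier variables with this coordinate interact with $\xi$. There is at most one central variable with a given coordinate, which settles the case that $\xi$ is central. Otherwise consider an edge $uv$ with $\xi\in X(u)$.

Let $\xi=(i,p,\sigma)$ be a leg variable, so that $\sigma=\sigma_i(u)$ and $h_i(u)>0$. An earlier leg variable $(i',p',\sigma')\in X(uv)$ has $i'\le i$. If $i'<i$, then $\sigma'\subseteq\sigma$ by (S4). If $i'=i$, then $\sigma'=\sigma$ by (S1). So $\sigma'$ is one of the at most $2^k$ subsets of $\sigma$, whichever edge $uv$ we consider.

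Let $\xi$ be a key variable with owner $x$. Then $x$ is $u$ or an earlier neighbour of $u$, and both $u$ and $v$ are within distance $2$ of $x$. By (S4), every leg variable $(i',p',\sigma')\in X(uv)$ has $\sigma'\subseteq\sigma_{D+1}(x)$, which leaves at most $2^k$ choices. An earlier key variable in $X(uv)$ has an owner $x'\le x$. This owner is $u$, or $v$, or an earlier neighbour of one of them. So, after deleting repetitions, one of the sequences $x,u,x'$ and $x,u,v,x'$ is a path from $x$ to $x'$ on which $x'$ is smallest. Hence $x'\in W(x)$, which leaves at most $d$ choices.
\end{proof}

Apply Lemma \ref{lem:drc} to $\calG$ with $B=2^b$, and let $\calG'$ be the resulting set. We assign the variables one at a time, in the above order, and maintain the following invariant.
\begin{itemize}
\item[$(*)$] For every edge $uv$ there is $g\in\calG'$ with $f(\xi)=g(\nu(\xi))$ for all $\xi\in X(uv)$ assigned so far.
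\end{itemize}
It holds at the start because $\calG'\ne\emptyset$, and at the end it implies (H1). Call a symbol \emph{admissible} for the next variable if assigning it preserves $(*)$.

\begin{claim}\label{cl:options}
At every step there are at least $q^{1-\delta}$ admissible symbols.
\end{claim}

\begin{proof}
Let $\xi$ be the next variable. Only the edges $uv$ with $\xi\in X(uv)$ matter, and if there are none, every symbol is admissible. By Claim \ref{cl:degenerate}, the sets $X(uv)$ for these edges have at most $B$ distinct intersections with the set of assigned variables. For each intersection, use $(*)$ to choose a member of $\calG'$ that agrees with $f$ on it. By Lemma \ref{lem:drc}, there are at least $q^{1-\delta}$ symbols $\omega$ such that $g[\nu(\xi)\to\omega]\in\calG'$ for every chosen $g$. By Claim \ref{cl:keys}, no variable in any of the intersections has coordinate $\nu(\xi)$. So all these symbols are admissible.
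\end{proof}

The central and leg variables determine the positions $\bx(v)$, and therefore the conflicts.

\begin{claim}\label{cl:load}
The central and leg variables can be assigned, preserving $(*)$, so that every vertex conflicts with at most $n^{3\delta}$ vertices.
\end{claim}

\begin{proof}
Give each of these variables in turn a uniformly random admissible symbol. By Claim \ref{cl:options}, the probability that $M$ given distinct variables receive prescribed values is at most $q^{-(1-\delta)M}$.

Call $u$ and $v$ \emph{related} if $\sigma_i(u)=\sigma_i(v)$ for some $i\in[D]$. By (S3), each vertex is related to at most $Dn^\delta$ vertices, including itself. Unrelated vertices have no leg variable in common, and by (S2) each vertex has at least $(D-k)L$ leg variables.

Put $m=\lceil2/\delta\rceil$. Fix a position $\bx$ and pairwise unrelated vertices $v_1,\dots,v_m$. The event $\bx(v_1)=\dots=\bx(v_m)=\bx$ prescribes the values of at least $m(D-k)L$ distinct variables. By \eqref{eq:words}, its probability is at most $n^{-(1+\delta)m}$. The probability that any event of this form occurs is therefore at most
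\[
q^{DL}\cdot n^m\cdot n^{-(1+\delta)m}\le 2n^{1+5\delta-2}=o(1).
\]
Fix an outcome in which none occurs. From any $mDn^\delta$ vertices we could greedily choose $m$ pairwise unrelated ones. Hence each position is taken by at most $mDn^\delta\le n^{2\delta}$ vertices, and the claim follows from \eqref{eq:close}.
\end{proof}

Finally we assign the key variables, one key at a time. Consider the next key, and let $\pi$ be its slot. Applying Claim \ref{cl:options} to its $\kappa$ variables in turn, and then \eqref{eq:keys}, we find at least $q^{(1-\delta)\kappa}\ge n^{5\delta}$ words for this key that preserve $(*)$. The key has at most $n^\delta$ holders. Each holder conflicts with at most $n^{3\delta}$ vertices, and each of those holds at most one key with slot $\pi$. So (H2) requires us to avoid at most $n^{4\delta}$ words of earlier keys, and a valid choice exists.

The resulting assignment satisfies (H1) and (H2). By Claim \ref{cl:embed}, the graph $\Gamma$ contains an induced copy of $H$ in colour $c$. Since $c$ was chosen before $H$, this proves Theorem \ref{thm:general}. \qed

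\subsection{The algorithmic aspects of the proof}

Suppose that we are given the colouring of $\Gamma$, together with an order and a partition of $V(H)$ that witness the two assumptions on $H$. Then the embedding can be found in expected polynomial time, for fixed $d,t,\eps$ and $k$. The set $[q]^\calK$ has polynomial size, so $\calG$, the offsets and the admissible symbols can all be found by exhaustive search. The same is true of $\calG'$, since the proof of Lemma \ref{lem:drc} samples only constantly many symbols. The one remaining random step is Claim \ref{cl:load}. It succeeds with probability $1-o(1)$, and its outcome is easy to check.

\end{document}
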